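# The geometric P=W conjecture for punctured curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the geometric P=W conjecture of Katzarkov, Noll, Pandit and Simpson for all generic $GL_n$-character varieties of punctured Riemann surfaces. The genus, the rank, the number of punctures and the multiplicities of the eigenvalues are arbitrary.

## 1. Introduction

Let $C$ be a compact Riemann surface of genus $g\ge0$, and let $C^\circ=C\setminus\{p_1,\dots,p_k\}$ with $k\ge1$. Put $G=GL_n(\mathbb C)$. Fix diagonal matrices $c_1,\dots,c_k\in G$ with eigenvalue multiplicities $\mu_{ji}$. We assume that they are *generic*: $\prod_j\det c_j=1$, and for $0<n'<n$ no product of $n'$ eigenvalues from each $c_j$ equals $1$. Put
$$\widehat M=\Big\{(A_i,B_i,X_j):\ \prod_{i=1}^g[A_i,B_i]\,X_1\cdots X_k=1,\ X_j\text{ conjugate to }c_j\Big\},\qquad M=\widehat M/PGL_n .$$
These are Betti moduli spaces of filtered local systems as in Huang–Sun [HS], with zero weights. If $M$ is nonempty, it is a smooth connected affine variety [HLR] of dimension
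$$d=2m=n^2(2g-2+k)-\sum\mu_{ji}^2+2 .$$
We assume $M\ne\emptyset$ and $d>0$.

There are two natural maps on a neighbourhood of infinity in $M$.

* Tame nonabelian Hodge theory [Si90, BB] identifies $M$ with a moduli space of parabolic Higgs bundles. The Hitchin map $h:M\to\mathbb A\cong\mathbb C^m$ is proper (see §7), and radial projection gives a map $\bar h$ to $S^{d-1}$.
* Let $\Delta$ be the dual complex of the boundary of a simple normal crossing (snc) compactification of $M$. A partition of unity subordinate to small neighbourhoods of the boundary components gives a map $\mathrm{ev}$ to $\Delta$. The pair $(\Delta,\mathrm{ev})$ is independent of choices up to homotopy; see [MMS, Appendix A].

**Theorem A.** *The complex $\Delta$ is homotopy equivalent to $S^{d-1}$. If $d>2$, then $M$ has a projective dlt compactification $(X,D)$ with $K_X+D\sim0$ whose dual complex is homeomorphic to $S^{d-1}$.*

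**Theorem B.** *There is a homotopy equivalence $\Phi:\Delta\to S^{d-1}$ such that $\bar h\simeq\Phi\circ\mathrm{ev}$ outside a compact subset of $M$.*

Theorem B is the geometric P=W conjecture [KNPS], [Si16, Conjecture 11.1], in the form stated for these varieties in [Su23]. The first assertion of Theorem A is its weak form.

**Previous results.** Simpson [Si16] proved the weak form for $SL_2$ in genus zero. Su [Su23] proved it when some $c_j$ has distinct eigenvalues. Su [Su26] also constructed log canonical log Calabi–Yau compactifications, without determining their dual complexes. For noncentral monodromy the full conjecture was, to our knowledge, known only in dimension two, through work of Szabó, Némethi–Szabó and Eper–Szabó (see the introduction of [HSu]).

For compact curves, the conjecture was proved in rank one and in genus one by Mauri–Mazzon–Stevenson [MMS], and in rank two by Huang–Su [HSu]. Reductive groups on compact curves are treated in the recent preprint [P1]; see also [P2].

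**Method.** We construct torus charts on a Weyl group cover of $M$ and deduce Theorem A (§§2–5). We then show that the growth rates of regular functions determine the Hitchin direction (§6), which produces $\Phi$. An integrality argument shows that $\Phi$ has degree $\pm1$ (§§7–8).

Cutting along curves goes back to [Si16], and is used together with Weyl groups in [P1]. The cells of §3 are those of Deodhar and Mellit [Me]. The asymptotics in §6 are related to those of [KNPS] and [SS]. The passage from finitely many functions to a compactification in §8 also appears in [HSu].

## 2. A criterion for the boundary to be a sphere

A *torus* is a variety isomorphic to some $(\mathbb C^*)^N$. A form on it is *invariant* if it has constant coefficients in the $d\log x_i$. Write $d\log x=\bigwedge_i d\log x_i$.

Valuations are real valued and trivial on $\mathbb C$, with the topology of pointwise convergence. A valuation is *monomial in $x$* if $v(\sum a_Ix^I)=\min_{a_I\neq0}v(x^I)$. The monomial valuations form a closed set, identified with $\mathbb R^N$.

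**Lemma 2.1.** *Let $E$ be a prime divisor on a smooth model of a finitely generated extension of $\mathbb C(x_1,\dots,x_N)$. Then $d\log x$ has at most a simple pole along $E$. It has a pole if and only if $\operatorname{ord}_E$ restricts to a nontrivial valuation monomial in $x$.*

*Proof.* After a monomial change of coordinates, $\operatorname{ord}_Ex_i=0$ for $i>1$. The first assertion is then clear. Both conditions in the second say that $\operatorname{ord}_Ex_1\ne0$ and that $x_2,\dots,x_N$ are algebraically independent on $E$. ∎

Let $\mathsf T$ be either $(\mathbb C^*)^I$ or a hypersurface $\prod_{a\in I}t_a=\pm1$ in it. Let $W$ be the product of the symmetric groups of the parts of a partition of $I$. The *roots* are the functions $t_a/t_b$, for $a\ne b$ in the same part. The *walls* are the irreducible components of the loci where a root equals $1$, and $\mathsf T^{\rm reg}$ is their complement.

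Let $(M,\sigma)$ be a smooth connected affine symplectic variety of dimension $d=2m$. A *Weyl chart* consists of a dense open set $M^\circ\subset M$ and a smooth morphism $\chi:M^\circ\to\mathsf T/W$ such that $\widetilde M=M^\circ\times_{\mathsf T/W}\mathsf T$ has the following properties.

* **(W1)** The projection $t:\widetilde M\to\mathsf T$ has irreducible general fibres, and its image meets every wall.
* **(W2)** $\widetilde M$ is birational to a torus $\mathbb T$ on which $t$ is a morphism and $\sigma$ is invariant with rational coefficients. Every $f\in\mathcal O(M)$ is regular on $t^{-1}(\mathsf T^{\rm reg})\subset\mathbb T$.

**Proposition 2.2.** *Suppose that $M$ has a Weyl chart.*

*(a) $M$ has a projective dlt compactification with $K_X+D\sim0$ and dual complex homeomorphic to $S^{d-1}$. Moreover $\Delta\simeq S^{d-1}$.*

*(b) Some snc compactification has a zero-dimensional stratum $p$ with two properties. The cochain dual to its simplex generates $H^{d-1}(\Delta;\mathbb Z)$. The small compact torus $T_p\subset M$ around $p$ lifts, up to homotopy, to every dense Zariski open subset of $\widetilde M$.*

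*Proof.* By (W1), $\mathbb C(\mathbb T)/\mathbb C(M)$ is Galois with group $W$.

*Step 1: the action on monomial valuations.* Let $V\cong\mathbb R^d$ be the space of monomial valuations of $\mathbb T$. The group $W$ preserves the invariant volume form $\omega=\sigma^m$. By Lemma 2.1 it preserves the rational points of $V$, and hence $V$.

The Poisson brackets $\{\log t_a,\log t_b\}$ are constant and $W$-invariant. Applying a transposition shows that each root Poisson commutes with every $t_c$. Let $\beta_1,\dots,\beta_r$ be simple roots, and let $\mathfrak a\cong\mathbb R^r$ be the reflection representation of $W$. The Hamiltonian vector fields of the $\log\beta_i$ generate a subtorus $\mathbb H$ of dimension $r$, and $W$ acts on their real span as on $\mathfrak a$. Thus $W$ acts birationally on $\mathbb T'=\mathbb T/\mathbb H$.

The form
$$\Omega=\sigma^{m-r}\wedge d\log\beta_1\wedge\dots\wedge d\log\beta_r$$
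vanishes nowhere on $\widetilde M$, because $(\beta_i)$ is a submersion. It is invariant and is killed by contraction with the Lie algebra of $\mathbb H$. So it is an invariant volume form on $\mathbb T'$. As $W$ preserves it up to sign, $W$ acts on the space $V'$ of monomial valuations of $\mathbb T'$.

We obtain equivariant linear surjections
$$V\longrightarrow V'\xrightarrow{\ \kappa\ }\mathfrak a,\qquad\kappa(v)=(v(\beta_i))_i .$$
The first has kernel $\mathfrak a$. For $\xi$ in this kernel, $w(v+\xi)=wv+w\xi$, since $w$ takes monomials to $\mathbb H$-eigenfunctions.

*Step 2: the reflection $s$ in a simple root $\beta$ fixes $\{v\in V':v(\beta)=0\}$ pointwise.* By (W1), the locus $\beta=1$ in $\widetilde M$ has a component $F$. This is a smooth divisor fixed pointwise by $s$. Choose coordinates $x_i$ on $\mathbb T'$ such that $\beta$ is a power of $x_1$ and $x_1|_F=1$. Then $s^*x_1=x_1^{-1}$. Put $y=(x_1-1,x_2,\dots,x_{d-r})$. Then
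$$d\log y=\frac{x_1}{x_1-1}\,d\log x,\qquad s^*d\log y=x_1^{-1}d\log y .$$

Let $V^+$ be the half-space of valuations monomial in $y$ with $v(y_1)\ge0$. Its boundary is the hyperplane in question. In its interior $v(x_1)=0$, so Lemma 2.1 shows that $s$ preserves $V^+$.

Since $\Omega$ does not vanish along $F$, the form $d\log y$ has a pole there. Hence $\operatorname{ord}_F$ restricts to an interior point $v_0$ of $V^+$. The function $f_i=s^*y_i/y_i$ satisfies $f_i\,s^*f_i=1$, so $f_i|_F=\pm1$. Thus $v(f_i\mp1)>0$ at $v=v_0$, and also at all nearby $v\in V^+$. For these $v$ we have $v(s^*y_i)=v(y_i)$, so $sv=v$.

By Newman's theorem, a periodic homeomorphism of a connected manifold that fixes a nonempty open set is the identity. So $s$ fixes $V^+$.

*Step 3: the quotient.* Choose a linear splitting $V'=\mathfrak a\times\mathbb R^{d-2r}$. For dominant $\xi$, send $(w\xi,z)$ to $w\cdot(\xi,z)$. By Step 2 this is a well-defined equivariant homeomorphism $\mathfrak a\times\mathbb R^{d-2r}\to V'$. Averaging a linear section of $V\to V'$ over $W$ gives an equivariant section. Therefore
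$$V\cong\mathfrak a_{\mathbb C}\times\mathbb R^{d-2r},$$
compatibly with $W$ and with scaling. Chevalley's theorem gives $\mathfrak a_{\mathbb C}/W\cong\mathbb C^r$, with scaling acting by positive weights. Hence $(V\setminus0)/(W\times\mathbb R_{>0})\cong S^{d-1}$.

*Step 4: if $f\in\mathcal O(M)$ and $v(f)\ge0$ on $V$, then $f$ is constant.* By (W1), $\mathbb T\cong\mathsf T\times\mathbb T_0$. By (W2), $f$ is a Laurent polynomial on $\mathbb T_0$ with coefficients in $\mathcal O(\mathsf T^{\rm reg})$. The valuations trivial on $\mathbb C(\mathsf T)$ show that $f$ depends only on $t$. As $t$ is smooth and meets every wall, $f$ has no pole along a wall. So $f$ is a Laurent polynomial with $v(f)\ge0$ for all monomial $v$, and is constant.

*Step 5: the compactification.* Since $M$ is affine, it has a projective snc compactification $(X,D)$ in which $D$ is the support of an effective ample divisor $H$. If a divisor $E'$ lies over $E$ in a finite extension, with ramification index $e$, then
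$$1+\operatorname{ord}_{E'}\omega=e(1+\operatorname{ord}_E\omega).\tag{2.1}$$
So Lemma 2.1 gives $K_X+D\sim D':=\operatorname{div}\omega+D\ge0$, with $D'$ supported on $D$.

A section $f\omega^j$ of $j(K_X+D)$ has poles of order at most $j$ on every model of $\mathbb C(\mathbb T)$. Thus $v(f)\ge0$ on $V$. By Step 4, $K_X+D$ has Iitaka dimension zero.

For small rational $\epsilon>0$ and general $H'\sim_{\mathbb Q}H$, the pair $(X,D-\epsilon H+\epsilon H')$ is klt with big boundary. By [BCHM], a $(K_X+D)$-minimal model program with scaling ends with a dlt pair $(X_0,D_0)$ whose log canonical divisor is semiample. All contracted curves lie in the transforms of $D'$, so $M$ is untouched. The complement of the affine open set $M$ is divisorial, so it equals $D_0$. Finally, the transform of $D'$ is effective and semiample of Iitaka dimension zero, so it vanishes. Thus $\operatorname{div}\omega=-D_0$.

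The cone over the dual complex of $D_0$ is the closed set of valuations monomial at generic points of strata. Its rational rays are exactly the divisors along which $\omega$ has a simple pole. By (2.1), Lemma 2.1 and compactness, restriction of valuations maps $V$ onto this cone. The fibres are $W$-orbits by Galois theory. Step 3 now shows that the dual complex is homeomorphic to $S^{d-1}$.

Take a log resolution of $(X_0,D_0)$ that is an isomorphism over the snc locus. Its boundary complex $\Delta$ contains this sphere and is homotopy equivalent to it [dFKX, Theorem 3]. This proves (a). It also shows that every top simplex of the sphere is dual to a generator of $H^{d-1}(\Delta;\mathbb Z)$.

*Step 6: proof of (b).* Choose $v\in V$ with $\mathbb Q$-independent coordinates. Its $W$-orbit is free, since $v(\beta)\ne0$ for every root. Hence $v$ has the same value group on $\mathbb C(M)$ and on $\mathbb C(\mathbb T)$.

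On $X_0$, the valuation $v$ is monomial in local coordinates $z_i$ at a zero-dimensional stratum $p$. In coordinates $x$ on $\mathbb T$ we therefore have $z_i=a_ix^{I_i}(1+\epsilon_i)$, where $a_i\in\mathbb C^*$, $v(\epsilon_i)>0$, and the $I_i$ form a basis of $\mathbb Z^d$.

On the compact torus $|x_i|=e^{-\tau v(x_i)}$, each nonzero Laurent polynomial is dominated by one monomial as $\tau\to\infty$. So this torus eventually avoids any given hypersurface, and maps by a homotopy equivalence to a small product of punctured discs at $p$. ∎

## 3. Cells

Let $T$ be the diagonal torus, $N(T)$ the group of monomial matrices, and $U,U_-$ the upper and lower unitriangular groups. For maps $f_i$ from a variety to $G$, put
$$(f|f')=\operatorname{tr}(f^{-1}df\wedge df'\,f'^{-1}),\qquad(f_1|\cdots|f_r)=\sum_{i<r}(f_1\cdots f_i\,|\,f_{i+1}).$$
We use the following elementary rules.

* $(\cdots|f|f'|\cdots)=(\cdots|ff'|\cdots)+(f|f')$.
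* $(f|f^{-1})=0$. In particular, a word with product $1$ can be permuted cyclically.
* $(f|f')=0$ if one map takes values in $U$ and the other in $TU$ or $N(T)$. The same holds for $U_-$.
* For morphisms from a torus to $N(T)$, the form $(f|f')$ is invariant with integer coefficients.

Order the entries of $c_j$ so that its centralizer is the Levi factor of a block upper triangular group $P_j$, with unipotent radical $U_{P_j}$. Write $X_j=g_jy_jg_j^{-1}$ with $y_j\in c_jU_{P_j}$. This singles out an invariant flag $F_j=g_jP_j$. Up to a constant, the symplectic form of $M$ is [AMM, Bo, Me]
$$\sigma=(A_1|B_1|A_1^{-1}|B_1^{-1}|\cdots|g_1|y_1|g_1^{-1}|\cdots|g_k|y_k|g_k^{-1}).\tag{3.1}$$

**Lemma 3.1.** *Let $n_1,\dots,n_r$ be morphisms from a torus $\mathbb S$ to $N(T)$, with underlying permutations $w_i$. Let $U_i\subset U$ be closed $T$-stable subgroups containing $U\cap w_iU_-w_i^{-1}$, with $U_1=U$. Then*
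$$Z=\{u_1n_1\cdots u_rn_r=1\}\subset\mathbb S\times\textstyle\prod U_i$$
*is a finite union of locally closed cells $\mathbb S'\times\mathbb A^b$, with $\mathbb S'$ a torus. On each cell, the projection to $\mathbb S$ is given by a morphism $\mathbb S'\to\mathbb S$ with connected fibres, and $(u_1|n_1|\cdots|u_r|n_r)$ is an invariant integral form on $\mathbb S'$. The same holds for several such equations in disjoint sets of variables $u_i$.*

*Proof.* Let $e_\beta(z)$ denote the root subgroups and $\dot s_\beta$ the standard lifts of simple reflections. For $i>1$, a reduced word for $w_i$ expresses $u_in_i$ as a product of factors $e_\beta(z)\dot s_\beta$ with free coordinates $z$. These are followed by a $T$-valued function on $\mathbb S$ and a $U$-valued factor carrying the remaining coordinates of $u_i$.

Read the word from $n_1$ onwards, keeping the product read so far in the form $a\,\mathsf n\,c$. Here $a,c\in U$, and $\mathsf n\in N(T)$ depends only on torus coordinates. Factors in $T$ or $U$ are absorbed directly. Moving $c$ past $e_\beta(z)\dot s_\beta$ only translates $z$ by a function of earlier coordinates. There are then three cases.

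1. If $\mathsf n\beta>0$, move $e_\beta(z)$ into $a$ and replace $\mathsf n$ by $\mathsf n\dot s_\beta$. The coordinate $z$ is affine.
2. If $\mathsf n\beta<0$ and $z=0$, replace $\mathsf n$ by $\mathsf n\dot s_\beta$.
3. If $\mathsf n\beta<0$ and $z\ne0$, use $e_\beta(z)\dot s_\beta=e_{-\beta}(1/z)\beta^\vee(z)e_\beta(-1/z)$ and replace $\mathsf n$ by $\mathsf n\beta^\vee(z)$. Now $z$ is a torus coordinate.

At the end, the equation reads $\mathsf n=1$ and $u_1=(ac)^{-1}$. The components of $\{\mathsf n=1\}$ are tori. The fibres over $\mathbb S$ are connected, because any set of coroots of $GL_n$ spans a saturated lattice.

The substitution in case 3 involves a single variable, so it does not change the two-form. By the rules above, the form changes only when two monomial letters are multiplied. The final word has all its letters in $U$, so its form is zero. ∎

**Lemma 3.2.** *Suppose that $\chi$ satisfies (W1). Let $\mathbb S'\times\mathbb A^b$ be a cell with a morphism $t:\mathbb S'\to\mathsf T$, whose part over $\mathsf T^{\rm reg}$ has a morphism to $\widehat M$. Suppose that these induce a dominant rational map to $\widetilde M$ with irreducible general fibres, and that $\sigma$ pulls back to an invariant integral form on $\mathbb S'$. Then (W2) holds, and so does the following.*

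* **(W3)** *The map $\widetilde M\to M$ lifts to a rational map to $\widehat M$.*

*Proof.* Let $\mathbb T$ be the quotient of $\mathbb S'$ by the subtorus tangent to the kernel of the form. Both $\mathbb C(\mathbb T)$ and $\mathbb C(\widetilde M)$ are algebraically closed in the function field of the cell. The differentials of either field span the annihilator of that kernel on the cell. So the two fields coincide. Regularity of functions descends along the smooth surjection from the cell to $\mathbb T$, and a section of this surjection gives (W3). ∎

## 4. Weyl charts in positive genus

Assume $g\ge1$ and $d>2$. The case $n=1$ is trivial, so let $n\ge2$. Take $\mathsf T=T$ and $W=S_n$, and let $\chi$ be the characteristic polynomial of $A_1$.

Write the relation as $A_1A'K=1$, with $A'=B_1A_1^{-1}B_1^{-1}$. Call $(A_1,A',A_2,B_2,\dots,X_k)$ the *cut tuple*. Let $M^\circ$ be the locus where the cut tuple is irreducible and $A_1$ is regular, that is, has a cyclic vector.

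Consider the differential of the relation in the variables other than $A_1$. Its image is the orthogonal complement of the centralizer of the cut tuple, and so equals $\mathfrak{sl}_n$ over $M^\circ$. Thus $A_1$ is a submersion there, and $\chi$ is smooth on $M^\circ$.

**Proof of (W1).** For general $t\in T$, the classes $(t,t^{-1},c_1,\dots,c_k)$ are generic. The fibre of $\widetilde M$ over $t$ is then a torus bundle over a generic character variety of genus $g-1$. It is irreducible if nonempty [HLR].

Let $t$ be a general point of a wall. Since $d>2$, either $g\ge2$ or some $c_j$ is noncentral, so we can choose the factors of $K$ to make $K$ nonscalar. Sourour's theorem [So] says that a nonscalar invertible matrix is a product of two matrices with any prescribed eigenvalues compatible with its determinant. Write $K^{-1}=A_1A'$ with eigenvalues $t$ and $t^{-1}$.

The resulting tuple is irreducible, since taking determinants on an invariant subspace would contradict genericity. The relation is therefore submersive onto $SL_n$ when we vary $A_1,A'$ by conjugation and vary the factors of $K$. So there is a nearby solution in which $A_1,A'$ are regular with the same eigenvalues. Then $A'$ is conjugate to $A_1^{-1}$. This gives a point of $\widetilde M$ over $t$.

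**Proof of (W2) and (W3).** The slice $\{A_1=t\in T^{\rm reg}\}\subset\widehat M$ is irreducible, and is generically a torus bundle over $\widetilde M$. On a dense open subset of it, each other generator $Y\in\{B_1,A_2,\dots,B_g\}$ and each flag $F_j$ lies in a fixed Bruhat cell. Write
$$Y=p_Yn_Yq_Y^{-1},\qquad X_j=p_j\dot w_jc_jv_j\dot w_j^{-1}p_j^{-1}.$$
Here $p_Y,q_Y,p_j\in U$, $n_Y\in w_YT$, $v_j\in U_{P_j}$, and $w_j$ is a shortest coset representative. In particular $U_{P_j}\supset U\cap w_j^{-1}U_-w_j$. This parametrization is smooth with connected fibres.

Substitute these expressions into the cyclic relation. Apart from the $v_j$, the letters between consecutive monomial letters are:

* $q_{B_1}^{-1}t^{-1}q_{B_1}t$;
* the products $p^{-1}p'$ of consecutive terms of the sequence
$$p_{B_1},\ p_{A_2},\ q_{B_2},\ q_{A_2},\ p_{B_2},\ \dots,\ p_{B_g},\ p_1,\dots,p_k;$$
* $p_k^{-1}tp_{B_1}t^{-1}$.

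For $t\in T^{\rm reg}$, the map $p\mapsto p^{-1}tpt^{-1}$ is an automorphism of the variety $U$, by induction on root height. So these letters are free $U$-valued coordinates replacing the $p$'s and $q$'s.

Our parameter space is thus the part over $T^{\rm reg}$ of a variety $Z$ as in Lemma 3.1. The form (3.1) becomes the form of that lemma, since the contributions from expanding $Y$ and $Y^{-1}$ cancel. Apply Lemma 3.2 to the dense cell. ∎

## 5. Weyl charts in genus zero

Assume $g=0$ and $d>2$. We cut the sphere along a circle through all the punctures and describe $M$ by two polygons of flags.

### 5.1. Reduction to the fundamental region

The flags $F_j$ form a representation of a star-shaped quiver. Its dimension vector $\alpha$ satisfies $d=2-2q(\alpha)$, where $q$ is the Tits form. By [CS], $M$ is the moduli space of $\alpha$-dimensional modules over a multiplicative preprojective algebra, and genericity makes all these modules simple.

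Reflection functors identify $M$ with a moduli space of the same kind whose dimension vector lies in the fundamental region [CS, Theorem 1.7 and §5], [Ya]. They work over any extension field, so they preserve (W3). We therefore assume that $\alpha$ lies in the fundamental region.

After this reduction, the scalars in different blocks of $c_j$ need not be distinct. We use only that $\prod\det c_j=1$ and that $M$ is the smooth connected affine moduli space of tuples $(X_j,F_j)$ as in §3, all irreducible, with symplectic form (3.1).

Put $\mathcal N=\prod_jG/P_j$. Call a configuration of flags *simple* if all its endomorphisms are scalar. Since $q(\alpha)<0$, Kac's inequality [Ka] gives
$$q(\alpha)<\sum_iq(\alpha_i)$$
for every nontrivial decomposition of $\alpha$ into nonzero dimension vectors.

Consider pairs consisting of a configuration and an idempotent or nilpotent endomorphism of fixed type. Let the $\alpha_i$ be the dimension vectors of the eigenspaces or of the successive quotients of the kernel filtration, respectively. Counting matrices that commute with the endomorphism shows that these pairs have dimension at most $\dim\mathcal N+q(\alpha)-\sum q(\alpha_i)$. Nilpotent endomorphisms can be scaled, so we obtain:

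**(K)** The general configuration is simple. Configurations with a nonzero nilpotent endomorphism have codimension at least two. So do direct sums of two configurations of dimension vector $\alpha/2$.

### 5.2. Polygons

Indices $j$ are now cyclic. A flag $\Psi'$ refines a flag $\Psi$ by inserting the subspaces $\Psi_{i-1}+(\Psi_i\cap\Psi'_l)$. Starting with $(F_j)$, repeatedly refine each flag by its two neighbours, in a fixed order, until nothing changes. We obtain flags $\Psi_1,\dots,\Psi_k$ such that the graded pieces of neighbours are canonically isomorphic, up to a permutation. Let $\mathcal N^\circ$ be the dense open set on which every step has its generic relative position.

Conversely, take any tuple $(\Psi_j)$ with these final types and relative positions of neighbours. Each refinement step is an identity between coarsenings of two neighbours, so it depends only on their relative position. Hence the tuple is the canonical refinement of a point of $\mathcal N^\circ$. The same argument applies to families, including families over $\mathbb C[\epsilon]/\epsilon^2$.

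Let $Q_j\subset P_j$ be the standard parabolic of the type of $\Psi_j$, with Levi factor $L_j$. The relative position of $\Psi_j,\Psi_{j+1}$ is a permutation $w_j$ of blocks, order preserving on each block, with $w_jL_{j+1}w_j^{-1}=L_j$. A *polygon* is a solution of
$$u_1n_1\cdots u_kn_k=1,\qquad u_j\in U_{Q_j},\quad n_j\in w_jL_{j+1}.$$
Put $g_1=1$ and $g_{j+1}=g_ju_jn_j$. This identifies a polygon with a point of $\mathcal N^\circ$ together with frames $g_j$ adapted to both $\Psi_{j-1}$ and $\Psi_j$, modulo $G$. The choices of $g_{j+1}$ form a torsor under a group isomorphic to $L_j\ltimes E_j$, where
$$E_j=U_{Q_j}\cap w_jU_{Q_{j+1}}w_j^{-1}.$$
In particular, the variety $\mathcal P$ of polygons is smooth and irreducible. The group $E=\prod E_j$ acts on it, fixing $n$, by
$$u_j\longmapsto(n_{j-1}^{-1}e_{j-1}n_{j-1})\,u_j\,e_j^{-1}.\tag{5.1}$$

The matrix $n_1\cdots n_k$ permutes the blocks of $L_1$, and each cycle of blocks has a first-return map. The conjugacy classes of these return maps classify $(n_j)$ up to changes of frame in $\prod L_j$.

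Let $t=(t_a)$ list the eigenvalues of the return maps. The equation $\det(n_1\cdots n_k)=1$ defines a hypersurface $\mathsf T=\{\prod t_a=\pm1\}$, with a fixed sign. Let $W$ permute the eigenvalues of each return map. Call a polygon *good* if its configuration is simple and its return maps are regular.

**Lemma 5.1.**

1. *At a simple polygon, $(u,n)\mapsto n$ is a submersion to $\{\det(n_1\cdots n_k)=1\}$.*
2. *For every polygon $(u,n)$, the action (5.1) on $\prod_jU_{Q_j}/U_{P_j}$ is simply transitive.*
3. *For general $t$ in a wall, the polygons with eigenvalues $t$ that are not good have dimension less than $\dim\mathcal P-\dim\mathsf T$.*

*Proof.* Write $\mathfrak p(\Psi)$ for the stabilizer of a flag in $\mathfrak g$.

(1) The differential of the equation in the $u_j$ has image $(\bigcap_j\mathfrak p(\Psi_j))^\perp=\mathfrak{sl}_n$.

(2) Under the trace form, the differential of the orbit map at $u$ is dual, up to sign, to
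$$\bigoplus_j\mathfrak p(F_j)/\mathfrak p(\Psi_j)\longrightarrow\bigoplus_j\mathfrak g/(\mathfrak p(\Psi_j)+\mathfrak p(\Psi_{j+1})),\qquad(\xi_j)\mapsto(\xi_j-\xi_{j+1}).$$
The kernel consists of first-order deformations of $(\Psi_j)$ that preserve $(F_j)$ and the relative positions. It is zero by uniqueness of the refinement. So the orbit is open. Orbits of unipotent groups on affine varieties are closed, so the action is transitive.

Now compute $\dim\mathcal P$ in two ways, from frames and from (1):
$$\dim\mathcal N+\sum\dim L_j+\dim E-n^2=\sum\dim L_j+\sum\dim U_{Q_j}-n^2 .$$
This gives $\dim E=\sum\dim U_{Q_j}/U_{P_j}$. The stabilizers are finite, hence trivial.

(3) By (1), the assertion holds for simple polygons with a nonregular return map. Suppose that a configuration is decomposable. Its canonical refinement decomposes too, and the determinant relation for a summand makes a nonempty proper subproduct of the $t_a$ equal to $\pm1$.

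At a general point of a wall, this is possible only if there are exactly two $t_a$, belonging to a single return map. In that case both summands have dimension vector $\alpha/2$. By (K), all the nonsimple polygons in question therefore lie in a fixed subset of codimension at least two. Its fibre over a general point of the wall has dimension at most $\dim\mathcal P-2-(\dim\mathsf T-1)$. ∎

### 5.3. The chart

Let $\mathcal Z$ be the variety of pairs of polygons $(u_j,n_j)$ and $(u_j',c_jn_j)$. By Lemma 5.1(2), applied to the first polygon,
$$\mathcal Z\cong E\times\mathcal Z_0,\qquad\mathcal Z_0=\{u_j'\equiv u_j\bmod U_{P_j}\}.$$
On $\mathcal Z_0$ put $y_j=u_j'c_ju_j^{-1}\in c_jU_{P_j}$ and $X_j=g_jy_jg_j^{-1}$. The equation of the second polygon is exactly $X_1\cdots X_k=1$. Thus $\mathcal Z_0$ parametrizes the points of $M$ with $(F_j)\in\mathcal N^\circ$, together with adapted frames. The resulting map $\mathcal Z\to M$ is smooth with connected fibres.

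Let $M^\circ$ be the image of the pairs of good polygons. Let $\chi$ record the eigenvalues for the first polygon; it is smooth by Lemma 5.1(1).

Replacing $n_j$ by $c_jn_j$ multiplies each return map by a scalar, and so induces a translation $t\mapsto\gamma t$ of $\mathsf T$. Put
$$Y=\{(\pi,\pi',t)\in\mathcal P\times\mathcal P\times\mathsf T:\ \pi,\pi'\text{ have eigenvalues }t,\gamma t\},$$
and let $Y^\circ$ be the part where both polygons are good. By (K) and Lemma 5.1(1), $Y^\circ$ is nonempty and smooth over $\mathsf T$, of relative dimension $2(\dim\mathcal P-\dim\mathsf T)$.

Regular matrices with equal eigenvalues are conjugate, and their centralizers are connected. So a point of $Y^\circ$ becomes a point of $\mathcal Z$ after a change of frames of $\pi'$, and the possible changes form a connected family of constant dimension. Hence $M^\circ\neq\emptyset$, and the components of $\widetilde M$ correspond $W$-equivariantly to those of $Y^\circ$.

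Now let $\mathbb S=\{(n_j)\in\prod w_jT:\det(n_1\cdots n_k)=1\}$. The return maps are diagonal here, and $t:\mathbb S\to\mathsf T$ is surjective with connected fibres. Put
$$Z=\Big\{(n,u,u')\in\mathbb S\times U^k\times U^k:\ \prod_ju_jn_j=1=\prod_ju_j'c_jn_j\Big\}.$$
Absorbing the $L_j$-components of $u_j,u'_j$ into the following letters defines a morphism $Z\to Y$ over $\mathsf T$.

Over $\mathsf T^{\rm reg}$, these components can instead be removed, for each polygon, by a unique change of frames in $\prod(U\cap L_j)$. This follows from the automorphism $p\mapsto p^{-1}tpt^{-1}$ of §4, applied to each return map. So $Z^{\rm reg}$ is the product of an affine space with the locus in $\mathcal Z$ where $n\in\mathbb S$ and $t$ is regular. It maps smoothly, with connected fibres, onto the cover that orders the eigenvalues.

To compute the form on this locus in $\mathcal Z_0$, put $h_j=g_j^{-1}g_{j+1}=u_jn_j$. Subtracting $(g_1|g_1^{-1}|\cdots|g_k|g_k^{-1})=0$ from (3.1) gives
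$$\sigma=(y_1|h_1|\cdots|y_k|h_k)-(h_1|\cdots|h_k)=(u_1'|c_1n_1|\cdots|u_k'|c_kn_k)-(u_1|n_1|\cdots|u_k|n_k).$$
By the rules of §3, the last expression is unchanged by (5.1) and by unipotent changes of frame. So it is valid on $Z^{\rm reg}$.

Fix a component $Y_0$ of $Y^\circ$, and take the cell of Lemma 3.1 that is dense in the corresponding component of $Z^{\rm reg}$. Its torus $\mathbb S'$ dominates $\mathbb S$ by Lemma 5.1(1). Hence $\mathbb S'\to\mathsf T$ is surjective with connected fibres.

It follows that the closure of $Y_0$ in $Y$ has a nonempty fibre over every $t$, necessarily of dimension at least $2(\dim\mathcal P-\dim\mathsf T)$. For general $t$ in a wall, Lemma 5.1(3) shows that this fibre meets $Y^\circ$, and hence $Y_0$. So every transposition in $W$ fixes a point of $Y_0$, and therefore preserves $Y_0$.

Since $M$ is irreducible, $W$ is transitive on the components. Thus $\widetilde M$ is irreducible. We have proved (W1), and Lemma 3.2 gives (W2) and (W3). ∎

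**Proof of Theorem A.** For $d>2$, apply Proposition 2.2. For $d=2$, the complex $\Delta$ is a graph, which is connected because $M$ is affine. The $E$-polynomial of $M$ is monic and palindromic of degree $d$ [HLR]. Its constant term, which is $1-\chi(\Delta)$, therefore equals $1$. So $\Delta\simeq S^1$. ∎

## 6. Growth of functions determines the Hitchin direction

Let $\mathcal H$ be the space of Hermitian inner products on $\mathbb C^n$. Let $\vec d(o,o')\in\mathbb R^n$ be the decreasing list of logarithms of singular values of the identity map from $o$ to $o'$. Its Euclidean norm is the usual CAT(0) distance. A metric $w$ on a flat bundle is an equivariant map to $\mathcal H$. Write $\mathcal E(w;\Omega)$ for its Dirichlet energy on $\Omega$.

Near each puncture use a coordinate $e^{-y+i\vartheta}$, with $y\ge0$. Let $C_R$ be the complement of the regions $y>R$.

For $x\in M$, let $u_x$ be the tame harmonic metric, which is unique up to a scalar. The flat connection is $\nabla+\varphi+\varphi^*$, with $\nabla$ unitary, and the energy density is $|\varphi+\varphi^*|^2$. The Betti weights are zero and the $X_j$ are semisimple, so $u_x$ is bounded on each strip $y\ge0$, $0\le\vartheta\le2\pi$ by Simpson's estimates [Si90]. Below, $K$ denotes constants independent of $x$.

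### 6.1. Three lemmas

**Lemma 6.1.** *For $R\ge1$, $R'\ge0$ and every Lipschitz metric $w$ on $x|_{C_R}$,*
$$\mathcal E(u_x;C_{R'})\le\mathcal E(w;C_R)+K\big(\mathcal E(w;C_R\setminus C_{R-1})+R'+1\big),$$
*with $K$ independent of $R$ and $R'$.*

*Proof.* Put $\Lambda^2=1+\mathcal E(w;C_R\setminus C_{R-1})$. At each puncture choose a circle in $C_R\setminus C_{R-1}$ with $\int|\partial_\vartheta w|^2\le\Lambda^2$. Let $o$ be a value of $w$ on it.

The monodromy $X_j$ moves $o$ by at most $K\Lambda$. Its spectral projectors are fixed polynomials in $X_j$, so they have norm at most $e^{K\Lambda}$. Thus $o$ is within $K\Lambda$ of an inner product that makes the eigenspaces orthogonal. Such a point realizes the minimal displacement $l_j$ of $X_j$.

Over a cylinder of length one, interpolate geodesically from the chosen circle to the constant-speed equivariant geodesic through this point. This costs energy at most $K\Lambda^2$. Then continue independently of $y$. With $e_0=\sum l_j^2/2\pi$, the new metric $w'$ satisfies
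$$\mathcal E(w';C_S)\le\mathcal E(w;C_R)+K\Lambda^2+e_0S$$
for large $S$.

Let $u_S$ minimize energy on $C_S$ with the boundary values of $w'$. Each circle around $p_j$ contributes at least $l_j^2/2\pi$, so
$$\mathcal E(u_S;C_{R'})\le\mathcal E(w;C_R)+K\Lambda^2+e_0R'.$$
The distance from $u_S$ to $u_x$ is subharmonic, so it is bounded independently of $S$. A subsequence of $u_S$ therefore converges locally smoothly to a harmonic metric at bounded distance from $u_x$. By uniqueness, the limit is a scalar multiple of $u_x$. ∎

Choose a holomorphic immersion $C^\circ\to\mathbb C$ [GN], and use the induced flat metric. For small $\eta$, an equilateral triangular lattice of side $\eta$ lifts to a triangulation near $C_R$. Let $\mathcal T$ be the finite set of triangles meeting $C_R$.

Inner products at the vertices of $\mathcal T$ extend to a Lipschitz metric $w$ such that, on each triangle $\tau$,
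$$\mathcal E(w;\tau)\le\frac1{2\sqrt3}\sum_{e\subset\tau}d_e^2 ,\tag{6.1}$$
where $d_e$ is the distance in $\mathcal H$ between the endpoint values. Indeed, map $\tau$ affinely to the Euclidean comparison triangle; this map has exactly the stated energy. Then use Reshetnyak's $1$-Lipschitz map from the comparison triangle to $\mathcal H$. The pieces agree on the edges, which map to geodesics.

Let $A_e$ be parallel transport along an oriented edge. We include both orientations of each edge.

**Lemma 6.2.** *For each $\mathcal T$ there are finitely many $f_P\in\mathcal O(M)$, and linear forms $L_P$ in real variables $z=(z_{e,j})_{e,\,1\le j\le n}$, with the following properties.*

1. *If some inner products at the vertices satisfy $\log\|\wedge^jA_e\|\le z_{e,j}$, then $\log|f_P(x)|\le L_P(z)+K$.*
2. *If $\log|f_P(x)|\le L_P(z)+\delta$ for all $P$, with $\delta\ge0$, then some inner products satisfy $\log\|\wedge^jA_e\|\le z_{e,j}+\delta+K$.*

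*Proof.* The group $G^{\rm vertices}$ of changes of frame acts on $\bigoplus_{e,j}\operatorname{End}(\wedge^j\mathbb C^n)$. Choose generators $P$ of the invariant ring that are homogeneous in each summand. Put $f_P=P((\wedge^jA_e))$, and let $L_P$ be the pairing with the multidegree of $P$. For $\mathbf v=(e^{-z_{e,j}}\wedge^jA_e)$ we have $P(\mathbf v)=e^{-L_P(z)}f_P(x)$. This proves (1).

By Kempf–Ness, the vectors of minimal norm in their orbits form a closed cone. It meets every orbit closure, and it meets the null cone only at $0$. Compactness of its unit sphere gives
$$\inf_g\|g\mathbf v\|\le K\max_P|P(\mathbf v)|^{1/\deg P}.$$
Declaring nearly optimal frames orthonormal proves (2). ∎

**Lemma 6.3.** *Let $\dot Y=N(t)Y$ and $Y(0)=1$, where $\|N(t)-N_0\|\le\delta$ on $[0,\tau]$ and $N_0$ is Hermitian. The ordered logarithms of the singular values of $Y(\tau)$ differ from the ordered eigenvalues of $\tau N_0$ by at most $K\delta\tau$, with $K$ depending only on $n$.*

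*Proof.* Using exterior powers, it suffices to treat the largest singular value. The upper bound is Gronwall's inequality.

Let $a_1\ge\dots\ge a_n$ be the eigenvalues of $N_0$. Let $j$ be the first index with $a_j-a_{j+1}>2\delta$, or $j=n$ if there is none. Split solutions as $y=y_++y_-$ at this gap. On the boundary of the cone $|y_+|\ge|y_-|$,
$$\tfrac12\tfrac d{dt}(|y_+|^2-|y_-|^2)\ge(a_j-a_{j+1}-2\delta)|y_+|^2>0,$$
so the cone is preserved. Inside it, $\frac d{dt}\log|y_+|\ge a_j-2\delta\ge a_1-2n\delta$. ∎

### 6.2. Limits of Higgs fields

Choose generators $f_i$ of $\mathcal O(M)$ and put $H(x)=1+\sum_i\log^+|f_i(x)|$. Apply Lemma 6.2(2) to one triangulation near $C_1$, with all $z_{e,j}$ equal to a large multiple of $H(x)$. Then (6.1) and Lemma 6.1 give
$$\mathcal E(u_x;C_R)\le K(H(x)^2+R).\tag{6.2}$$
The Bochner formula for harmonic maps to $\mathcal H$ gives the standard interior estimate
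$$\sup_{C_R}|\varphi|^2+\int_{C_R}\big(|\nabla\varphi|^2+|[\varphi,\varphi^*]|^2\big)\le K_R\,\mathcal E(u_x;C_{R+1}).\tag{6.3}$$
Bounding the holonomy along generating loops gives
$$H(x)\le K\big(1+\sup\nolimits_{C_0}|\varphi|\big).\tag{6.4}$$

Let $x_\nu\to\infty$, and put $s_\nu=H(x_\nu)$ and $\psi_\nu=\varphi_\nu/s_\nu$. The characteristic polynomials of $\psi_\nu$ are bounded in a finite-dimensional space. Pass to a subsequence along which they converge to a polynomial $a$. We call $a$ a *Hitchin limit* of the sequence.

For a real tangent vector $\xi$, let $\lambda(\xi)\in\mathbb R^n$ be the decreasing list of the numbers $-2\operatorname{Re}\zeta(\xi)$, where $\zeta$ runs over the roots of $a$. Put $|\lambda|^2=|\lambda(\xi)|^2+|\lambda(i\xi)|^2$ for a unit vector $\xi$.

By (6.2) and (6.3), on each $C_R$ the fields $\psi_\nu$ are uniformly bounded, $\nabla\psi_\nu$ is bounded in $L^2$, and $[\psi_\nu,\psi_\nu^*]\to0$ in $L^2$. By compactness, a bounded matrix that almost commutes with its adjoint is close to a normal matrix. So the ordered eigenvalues of $-(\psi_\nu+\psi_\nu^*)(\xi)$ converge in measure to $\lambda(\xi)$, and
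$$s_\nu^{-2}\mathcal E(u_{x_\nu};C_R)\longrightarrow\int_{C_R}|\lambda|^2 .\tag{6.5}$$
By (6.2), $\lambda\in L^2(C^\circ)$. By (6.3) and (6.4), $\lambda\ne0$. Thus every Hitchin limit has a nonzero root.

**Proposition 6.4.** *There is a countable set $\mathcal A\subset\mathcal O(M)$ with the following property. Suppose that $x_\nu,x_\nu'\to\infty$ have Hitchin limits $a,a'$, along the same indices, and that*
$$\frac{\log^+|f(x_\nu)|}{H(x_\nu)}-\frac{\log^+|f(x'_\nu)|}{H(x'_\nu)}\longrightarrow0\qquad(f\in\mathcal A).$$
*Then $a=a'$.*

*Proof.* Use the triangulations with $R$ and $1/\eta$ integers and with edge directions at rational multiples of $\pi$. Let $\mathcal A$ be the multiplicative set generated by the $f_i$ and all the corresponding $f_P$. Primes denote the data of the second sequence.

Pass to a subsequence on which $p(f)=\lim s_\nu^{-1}\log|f(x_\nu)|\in[-\infty,\infty)$ and $p'(f)$ exist for all $f\in\mathcal A$. Their positive parts agree, and $p(f_i)=p'(f_i)>0$ for some $i$. Considering $ff_i^N$ for large $N$ shows that $p=p'$.

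Fix $R$ and the three lattice directions $\xi_1,\xi_2,\xi_3$. For an oriented edge $e$, let $b_{\nu,e}$ be $(s_\nu\eta)^{-1}$ times the vector distance between the values of $u_{x_\nu}$ at its ends. These vectors are bounded uniformly in $\nu$ and $\eta$. Pass to a subsequence with $b_{\nu,e}\to b_e$ for every $\eta$ and $e$, and likewise for $b'_e$. Let $\lambda_e$ be the value of $\lambda$ on the unit tangent at the midpoint of $e$.

*Step 1: we claim that*
$$\eta^2\sum_e|b_e-\lambda_e|^2\longrightarrow0\qquad(\eta\to0).\tag{6.6}$$
Fix $\epsilon>0$, and place a rectangle of width $\epsilon\eta$ along each edge. For each $\nu$, all but $O(\epsilon^{-3})$ of these rectangles satisfy $\int|\nabla\psi_\nu|^2\le\epsilon^3$.

Consider a rectangle satisfying this bound. By Fubini and Cauchy–Schwarz, on at least half of its segments parallel to $e$, the oscillation of $\psi_\nu$ in a $\nabla$-parallel frame is at most $2\epsilon$. Take $\eta$ small and then $\nu$ large. By convergence in measure and continuity of $\lambda$, one of these segments contains a point where the eigenvalues of $-(\psi_\nu+\psi_\nu^*)$ in the direction of $e$ are within $\epsilon$ of $\lambda_e$.

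Apply Lemma 6.3 to this segment. Moving its ends to those of $e$ changes the vector distance by $O(s_\nu\epsilon\eta)$. Hence $|b_{\nu,e}-\lambda_e|=O(\epsilon)$. The expression in (6.6) is therefore $O(\epsilon^2+\eta^2\epsilon^{-3})$, which proves the claim.

*Step 2: an averaged competitor.* Put $\bar b_e=(b_e+b_e')/2$. Let $z_{e,j}$ be $\eta$ times the sum of the first $j$ entries of $b_e$, and define $z'$ and $\bar z$ similarly. Lemma 6.2(1) gives $p(f_P)\le L_P(z)$ and $p'(f_P)\le L_P(z')$. Since $p=p'$, we get $p(f_P)\le L_P(\bar z)$.

Lemma 6.2(2) now gives inner products at the vertices for $x_\nu$ with
$$\log\|\wedge^jA_e\|\le s_\nu(\bar z_{e,j}+o(1)).$$
Both orientations of each edge occur. So the normalized vector distances are bounded, and each of their limits has partial sums at most those of $\bar b_e$, with equal total sum. By majorization, each limit has norm at most $|\bar b_e|$.

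Extend these inner products by (6.1) and apply Lemma 6.1. Let $\nu\to\infty$ and then $\eta\to0$. By (6.5) and (6.6), for every $R'$,
$$\int_{C_{R'}}|\lambda|^2\le\int_{C_R}\rho+K\int_{C_R\setminus C_{R-1}}\rho,\qquad\rho=\frac23\sum_{i=1}^3\Big|\frac{\lambda(\xi_i)+\lambda'(\xi_i)}2\Big|^2 .$$
The function $\rho$ is integrable. Letting $R,R'\to\infty$ gives $\int|\lambda|^2\le\int\rho$. By symmetry, $\int|\lambda'|^2\le\int\rho$.

*Step 3: conclusion.* Since $|\lambda(\xi)|^2$ is a quadratic form in $\xi$, we have $|\lambda|^2=\frac23\sum_i|\lambda(\xi_i)|^2$. The parallelogram identity now forces $\lambda(\xi_i)=\lambda'(\xi_i)$. Varying the lattice directions gives $\lambda=\lambda'$.

The $j$-th power sum of the entries of $\lambda(\xi)$ is a polynomial in $\xi,\bar\xi$. Its coefficient of $\xi^j$ is, up to sign, the $j$-th power sum of the roots of $a$. Hence $a=a'$. ∎

## 7. The Hitchin fibre

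Under nonabelian Hodge theory, $M$ parametrizes stable parabolic Higgs bundles $(E,\varphi)$ of parabolic degree zero. The flags have types $\mu_{ji}$, and the residues act on their graded pieces by fixed scalars $b_{ji}$, with $\sum\mu_{ji}b_{ji}=0$.

Put $\ell=\gcd(\mu_{ji})$. Genericity excludes strictly semistable objects. It also implies $\gcd(\ell,\deg E)=1$: for a common factor $\ell'>1$, the product of the eigenvalues taken with multiplicities $\mu_{ji}/\ell'$ would be $1$. So there is a universal bundle $\mathbb E$, and we can perturb the parabolic weights to generic ones without changing the moduli space.

Let $h$ be the characteristic polynomial of $\varphi$. When $d=2$, we shall see that this is an $\ell$-th power, and we let $h$ be its monic $\ell$-th root. Fix a base point $o\in C^\circ$.

**Proposition 7.1.** *The map $h$ is proper, and its image is an affine subspace $\mathbb A$ of dimension $m$. There is a class $\theta$ with $\int_F\theta^m=m!$ on a general fibre $F$, as follows. If $d=2$, one can take $\theta\in H^2(M;\mathbb Z)$. If $d>2$, one can take*
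$$\theta=-c_1(\det R\Gamma(C,\mathbb E))+\frac{\chi(E)}n\,c_1(\mathbb E_o)\in H^2(M;\mathbb Q).\tag{7.1}$$

*Proof.* Let $b$ vary in the hyperplane $\sum\mu_{ji}b_{ji}=0$. With generic weights, the moduli spaces $M_b$ form a smooth family with a universal bundle, and the characteristic polynomial map on this family is proper; see [Yo]. We first treat general $b$.

Blow up the points $b_{ji}$ over $p_j$ in the total space of $K_C(\sum p_j)$, and remove the strict transforms of the fibres over the $p_j$. This gives a symplectic surface $S$. The spectral correspondence [DDP] identifies our Higgs bundles with pure one-dimensional sheaves on $S$ with compact support. The characteristic polynomial defines the support, counted with multiplicities.

Call the intersection numbers of a compact curve with the exceptional curves its *type*. By the residue theorem and the generality of $b$, every type has the form $j\mu/\ell$ with $j$ a positive integer. An integral curve of this type has arithmetic genus $1+j^2\rho$, where $\rho=(m-1)/\ell^2$ is an integer. Its normal bundle is its dualizing sheaf, so it moves in a family of at most that dimension.

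Curves of type $\mu$ form a nonempty affine space. They are defined by $\sum\mu_{ji}(\mu_{ji}+1)/2$ linear conditions on the characteristic coefficients, one of which is redundant by the residue theorem. Riemann–Roch shows that this space has dimension at least $m$.

Suppose that $m>1$ or $\ell=1$. The preceding bounds show that the space has dimension $m$ and that its general member is integral. The fibre over such a curve is its compactified Jacobian. By generic smoothness this is smooth, so the curve is smooth. The class (7.1) does not change when $\mathbb E$ is twisted by a line bundle from $M_b$, and it restricts to the principal polarization of the Jacobian. Hence $\int_F\theta^m=m!$.

Suppose that $m=1$. The type $\mu/\ell$ also occurs. In positive genus it has rank one, and in genus zero it is a root, so the existence theorem of [CS] applies. By the case $\ell=1$, its curves form a pencil $P_0+sP_1$ of disjoint integral curves of genus one, generically smooth.

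Any other compact integral curve would be disjoint from all of them, so $P_1$ would vanish on it. This is impossible, because $P_1$ has degree less than $n/\ell$ in the fibre coordinate. A stable sheaf is thus supported on one member of the pencil. It is supported there scheme-theoretically, since $s$ acts on it by a scalar.

So the characteristic polynomial is $(P_0+sP_1)^\ell$, and $F$ is a moduli space of stable bundles of coprime rank and degree on an elliptic curve $\Sigma$. The universal bundle gives a derived equivalence between $\Sigma$ and $F$ [Br]. The complex $R\Gamma(C,\mathbb E)$ and the graded pieces of the flags are the transforms of $\mathcal O_\Sigma$ and of zero-cycles of degrees $\mu_{ji}/\ell$. These generate the numerical $K$-group of $\Sigma$. Some integral combination $\theta$ of their first Chern classes therefore has degree one on $F$.

Finally, let $b$ tend to the given value. Along a subsequence, the affine spaces $h(M_b)$ converge to an affine space $\mathbb A$ of dimension $m$. Smoothness of the family gives $h(M)\subset\mathbb A$, and properness gives equality. Composing with a linear projection onto $\mathbb A$ gives, for nearby $b$, a proper family of maps to a fixed space. So the integral of $\theta^m$ over a general fibre is constant in $b$. ∎

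## 8. Proof of Theorem B

**Factorization.** Let $\mathbb R_{>0}$ act on characteristic coefficients by scaling $\varphi$. As $s\to\infty$, the spaces $s^{-1}\cdot\mathbb A$ converge to a graded linear subspace $\mathbb A_\infty$. A graded projection onto $\mathbb A_\infty$ restricts to an isomorphism on $\mathbb A$. Up to homotopy, we may therefore regard $\bar h$ as a map to
$$(\mathbb A_\infty\setminus0)/\mathbb R_{>0}\cong S^{d-1}.$$
By §6.2, a Hitchin limit (or its $\ell$-th root, if $d=2$) is a nonzero point of $\mathbb A_\infty$. Its class is the limit of $\bar h(x_\nu)$.

Fix a small $\epsilon>0$. Proposition 6.4 and a diagonal argument give a finite set $\mathcal F\subset\mathcal A$ and $\delta>0$ such that, for $x,x'$ near infinity,
$$\max_{f\in\mathcal F}\left|\frac{\log^+|f(x)|}{H(x)}-\frac{\log^+|f(x')|}{H(x')}\right|<\delta\quad\Longrightarrow\quad|\bar h(x)-\bar h(x')|<\epsilon .\tag{8.1}$$

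Choose an snc compactification, with simplicial dual complex $\Delta$, on which the $f_i$ and all $f\in\mathcal F$ extend to morphisms to $\mathbb P^1$. For each boundary component $D_j$, choose a continuous function $\tau_j\ge0$ on $M$. We take it to be supported near $D_j$ and locally equal to $-\log|z_j|+O(1)$, where $z_j$ is an equation of $D_j$. Then we may take $\mathrm{ev}=(\tau_j)/\sum\tau_j$.

If $a_j(f)$ is the pole order of $f$ along $D_j$, then
$$\log^+|f|=\sum_ja_j(f)\tau_j+O(1).$$
Likewise $H=\sum a_j\tau_j+O(1)$, with all $a_j>0$. So each ratio in (8.1) is a continuous function of $\mathrm{ev}(x)$, up to an error tending to zero at infinity.

Hence $\Delta$ has a finite open cover $(O_i)$ such that, near infinity, $\bar h$ varies by less than $\epsilon$ on each $\mathrm{ev}^{-1}(O_i)$. Each of these sets contains points arbitrarily near infinity; choose one such point $x_i$. Let $(\rho_i)$ be a partition of unity subordinate to the cover, and let $\Phi$ be the normalization of $\sum_i\rho_i\,\bar h(x_i)$. Near infinity, $\Phi\circ\mathrm{ev}$ and $\bar h$ are never antipodal, so they are homotopic.

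**Degree.** By Theorem A, it remains to show that $N=\deg\Phi$ equals $\pm1$. For this we may change the compactification.

Consider the coboundary map from $H^{d-1}$ of a neighbourhood of infinity to $H^d_c(M;\mathbb Z)\cong H_d(M;\mathbb Z)$. It sends $\bar h^*[S^{d-1}]$ to $\pm[F]$. So $[F]$ is divisible by $N$. If $d=2$, Proposition 7.1 gives $N=\pm1$.

If $d>2$, use the compactification and the point $p$ of Proposition 2.2(b). The coboundary of the pullback of the cochain dual to $p$ is $\pm[T_p]$. Therefore
$$[F]=\pm N[T_p].$$
By Proposition 2.2(b) and (W3), the $PGL_n$-bundle $\widehat M\to M$ is topologically trivial over $T_p$. Under nonabelian Hodge theory, this is the projective frame bundle of $\mathbb E_o$. Thus $c_1(\mathbb E_o)|_{T_p}$ is divisible by $n$, and (7.1) restricts to an integral class on $T_p$.

On a torus of dimension $2m$, the integral of $\theta^m/m!$ is the Pfaffian of $\theta$. We conclude that
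$$1=\int_F\frac{\theta^m}{m!}=\pm N\cdot\operatorname{Pf}(\theta|_{T_p}),\qquad\operatorname{Pf}(\theta|_{T_p})\in\mathbb Z .$$
Hence $N=\pm1$, and $\Phi$ is a homotopy equivalence. ∎
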